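\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\rg}{\operatorname{rg}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

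\title[Sampling random circuits beyond unital noise]
{Classical Sampling of Random Circuits Beyond Unital Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a polynomial-time classical algorithm that samples the output of
geometrically local random quantum circuits under weak non-unital noise, such
as amplitude damping. The error is inverse polynomial in total variation, on
average over the gates. The result holds in every lattice dimension and at
every depth above a constant multiple of the inverse noise rate. The degree of
the polynomial does not depend on that rate. These output distributions do not
anticoncentrate, so the truncation argument for depolarizing noise does not
apply. We instead approximate the conditional law of one output bit given any
collection of the others. The proof has two parts. The first compares
unnormalized likelihoods on a common record space, where the exterior of any
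region contributes a factor one, and recovers the conditional law from a local
linear program. The second bounds the centered gate fluctuations by two
exponential moments, uniformly in the size and depth of the circuit. The same
estimate proves exponential decay of the conditional mutual information of
the output, a property previously conjectured in this regime.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

Random circuit sampling asks for a bit string distributed like the measured
output of a typical quantum circuit. Under depolarizing noise of any constant
rate, this task has a polynomial-time classical solution once the output
anticoncentrates \cite{AGLLV}. Physical qubits also relax towards their ground
state. Relaxation is not unital and can remove entropy from the device, which
raises the following question \cite{FGGKS,Mele}:

\medskip
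\noindent\emph{Can a weak non-unital noise keep the output of a deep random
circuit hard to sample?}
\medskip

We show that it cannot, for nearest-neighbor circuits on a lattice of any fixed
dimension. Let $p$ be the output law, let $i$ be a qubit, and let $x_\Lambda$ be
the record of the outcomes on an arbitrary set $\Lambda$ of other qubits. We
construct an estimator $\widehat p_k$ such that
\begin{equation}\label{eq:target}
 \bE\left|p(x_i=0\mid x_\Lambda)-\widehat p_k\right|\le2^{-k},
 \qquad k\ge1.
\end{equation}
The expectation is over the gates and over a record drawn from $p$. The
estimator reads only a neighborhood of $i$ of radius $O(k)$. Its cost is
exponential in $k$, rather than in the volume of that neighborhood. Taking $k$
logarithmic in the number of qubits and drawing the bits one by one gives the
sampler.

\head{Relaxation changes the simulation problem.}
Depolarizing noise drives every circuit towards the maximally mixed state.
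Weak amplitude damping does not. It can be used to supply fresh qubits, and it
permits fault-tolerant computation for exponentially long times
\cite{BGH,SS}. A simulation at weak noise must therefore use the randomness of
the gates. Yet the output of a random circuit also stays far from flat: it
fails to anticoncentrate at every depth \cite{FGGKS}. Its likelihood relative
to a product law has an exponentially large second moment, and this moment is
the quantity that controls the error in the unital argument.

\head{Relation to previous work.}
The Pauli-path algorithm of Aharonov--Gao--Landau--Liu--Vazirani \cite{AGLLV}
builds on \cite{BMS,GD} and is extended in \cite{SYGY}. These sampling results
assume anticoncentration. Percolation arguments give samplers for noisy IQP
circuits beyond a constant depth \cite{RWL}, and constant-depth simulability of
general local circuits under depolarizing noise is conjectured in \cite{NRG}.

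For non-unital noise, Mele et al.\ \cite{Mele} and Angrisani et al.\ \cite{AMRCH}
estimate expectation values of random circuits. Such estimates do not control
conditional probabilities. The works closest to ours are those of Lee et al.\
\cite{Lee} and Zhang et al.\ \cite{Zhang}. Following Napp et al.\ \cite{Napp},
they reduce sampling to exponential decay of the conditional mutual
information. At weak noise they support this decay by numerical and heuristic
arguments, and the resulting algorithms are quasi-polynomial in dimension two
and higher. We prove the decay and obtain polynomial time in every dimension.
To our knowledge, no unconditional efficient sampler was known for deep
Haar-random circuits under weak amplitude damping.

A related argument is Guo's proof of propagation of chaos for continuously
observed quantum systems \cite{Guo}. That work also concerns a small subsystem
conditioned on the records of a large exterior. It places the system and a
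product reference on a common record space and compares unnormalized states.
Positivity and conservation of the mean trace then give an estimate with no
factor depending on the exterior \cite[Sections 3.1 and 5.1]{Guo}. The
interaction is treated as a centered fluctuation with an exponential moment
bound. We use a circuit counterpart of the first estimate, and our fluctuation
bound resembles the second, with the Haar average of a gate in
the role of the mean field. The relative-entropy inequality of \cite{Guo} is
not used.

\head{The first mechanism: linear comparison and local feasibility.}
We replace the gates in a region by their averages and consider the ratio of
the modified likelihood to the true one. This ratio may be very large on some
records, but its mean under the true law is at most one. The ratios for
different regions satisfy linear equations, which are the polymer equations of
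Gruber--Kunz \cite{GK}. Algorithms based on convergent cluster expansions
\cite{HPR} require uniformly small polymer weights, whereas ours are small only
on average. We therefore impose the equations and the likelihood bounds as a
linear program, and show that any two feasible points nearly agree. The use of
a linear program to certify a ratio follows Moitra \cite{Moitra}. The comparison
of two solutions is an algebraic form of disagreement percolation \cite{vdB}.

\head{The second mechanism: two moments of the gate fluctuations.}
A centered gate contributes only through Pauli strings that are nontrivial on
it. The squared contributions form a Markov chain on supports \cite{HL}. One
exponential moment shows that these supports have small density at the output.
A second shows that they rarely cover many qubits, and rests on the two-state
rule of Dalzell--Hunter-Jones--Brand\~ao \cite{DHB}. Interpolating between the
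two gives the decay required by the linear program. A related geometric
grouping of centered fluctuations is used by McGinley--Ho--Malz \cite{MHM} to
bound measurement-induced entanglement from below.

\head{Consequences and scope.}
The theorems cover every non-unitary qubit channel that moves the maximally
mixed state by at most a constant $\tau_*$, which depends only on the lattice
dimension. This includes all sufficiently weak noise, the regime in which
relaxation can support fault tolerance. Three cases are not treated: strongly
non-unital channels, connectivity without a lattice geometry, and, in dimension
at least two, depths below a constant multiple of the inverse noise rate. Our
value of $\tau_*$ is very small and the degree of the polynomial is very large.
The result is asymptotic and makes no claim about existing experiments.

\head{Organization.}
Section~\ref{sec:framework} introduces the model and states the two theorems.
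Section~\ref{sec:filter} derives \eqref{eq:target} from a fluctuation bound,
which is established in Section~\ref{sec:fluct}. Section~\ref{sec:proofs}
completes the proofs. The appendix contains two counting estimates.

\section{Mathematical framework and main results}\label{sec:framework}

\subsection{Qubit channels}

Let $\sigma=(\sigma^1,\sigma^2,\sigma^3)$ be the Pauli matrices. A qubit channel
$\cN$ acts on Bloch vectors by an affine map:
\[
 \cN\bigl(\tfrac12(I+u\cdot\sigma)\bigr)
 =\tfrac12\bigl(I+(Mu+\tau)\cdot\sigma\bigr),
 \qquad M\in\mathbb R^{3\times3},\quad \tau\in\mathbb R^3.
\]
It is unital when $\tau=0$. Set
\begin{equation}\label{eq:abs}
 a:=\tfrac13|\tau|^2,\qquad s:=\tfrac13\Tr(M^{\mathsf T}M),\qquad b:=1-a-s.
\end{equation}
We call $b=b(\cN)$ the \emph{noise rate}. The number $1-b$ is the contraction
coefficient used in \cite{Mele}. Amplitude damping with parameter $\gamma$ has
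$|\tau|=\gamma$ and $b=\frac23\gamma(2-\gamma)$.

\begin{lemma}\label{lem:channel}
If $|\tau|\le1/2$, then $b\ge0$ and $a\le|\tau|b$. Moreover, $b>0$ unless $\cN$
is unitary.
\end{lemma}

\begin{proof}
The affine map sends the unit ball into itself, so
$|e\cdot\tau|+|M^{\mathsf T}e|\le1$ for every unit vector $e$. Use an orthonormal
basis whose first vector is parallel to $\tau$. Then
$3(a+s)\le|\tau|^2+(1-|\tau|)^2+2$, which gives
$3b\ge2|\tau|(1-|\tau|)\ge|\tau|$. This proves both inequalities. If $b=0$, then
$\tau=0$ and $M$ is orthogonal, so the channel is unitary.
\end{proof}

\subsection{Noisy random circuits}

The qubits occupy a set $V\subset\mathbb Z^D$ with $|V|=n$. Distances are taken
in the supremum norm. The input is an arbitrary product state, and the circuit
has $d$ layers. Each layer is a fixed partition of $V$ into single qubits and
nearest-neighbor pairs. On each part $g$ acts a random gate drawn from a unitary
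$2$-design, for instance the Haar or the Clifford ensemble. All gates are
independent. After layer $t$, qubit $j$ passes through a fixed channel
$\cN_{j,t}$. At the end, all qubits are measured in the computational basis.

For given gates, $p$ denotes the law of the outcome $x\in\{0,1\}^V$, and
$p(x_\Lambda)$ its marginal on $\Lambda\subset V$. We write $\E$ for the
expectation over the gates, and $\bE$ for the expectation over the gates and
over $x\sim p$. An algorithm is given the realized gates, the channels and the
input, and can read their entries to any number of bits.

A \emph{causal path} is a sequence of qubits $j_1,\ldots,j_{d-1}$ in which
$j_t$ and $j_{t+1}$ belong to the same gate of layer $t+1$. Define
\[
 \beta:=\min_{\text{causal paths}}\ \sum_{t=1}^{d-1}b(\cN_{j_t,t}).
\]
When all channels are equal, $\beta=(d-1)b$.

\begin{hypothesis}\label{hyp}
Every channel $\cN_{j,t}$ satisfies $|\tau|\le\tau_*$, and $\beta\ge\beta_*$.
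\end{hypothesis}

\subsection{Main results}

\begin{theorem}\label{thm:filter}
For every $D\ge1$ there are constants $\tau_*\in(0,1/2]$, $\beta_*$ and $K$,
depending only on $D$, such that the following statements hold under
Hypothesis~\ref{hyp}.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=.3em]
\item For every $i\in V$, $\Lambda\subset V\setminus\{i\}$ and $k\ge1$, there is
an estimator $\widehat p_k\in[0,1]$ satisfying \eqref{eq:target}. It depends only
on the parts of the circuit and of $x_\Lambda$ within distance $Kk$ of $i$. It is
computed from them in deterministic time $(2^kd)^K$.
\item For all disjoint $F_1,F_2,F_3\subset V$, the conditional mutual
information under $p$, measured in bits, satisfies
\[
 \E\bigl[I(x_{F_1}:x_{F_3}\mid x_{F_2})\bigr]
 \le4|F_1|\,2^{-\dist(F_1,F_3)/(2K)}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sample}
Let $\tau_*$ and $\beta_*$ be as in Theorem~\ref{thm:filter}, and let
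$0<\varepsilon\le1/2$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=.3em]
\item Under Hypothesis~\ref{hyp}, a randomized classical algorithm running in
time $(nd/\varepsilon)^{K'}$ produces a sample from a law $\widetilde p$ such that
\begin{equation}\label{eq:TV}
 \E\bigl[d_{\mathrm{TV}}(p,\widetilde p)\bigr]\le\varepsilon.
\end{equation}
The constant $K'$ depends only on $D$.
\item Suppose that all channels equal a fixed non-unitary channel with
$|\tau|\le\tau_*$. Then \textup{(i)} applies at every depth $d\ge1+\beta_*/b$.
If $D=1$, then \eqref{eq:TV} is achieved in polynomial time at every depth, with
constants depending on $b$.
\end{enumerate}
\end{theorem}

In particular, amplitude damping with any parameter $0<\gamma\le\tau_*$ is
covered at all depths $d\ge1+\beta_*/\gamma$. Replacing $\varepsilon$ by
$\varepsilon\delta$ and using Markov's inequality gives error at most
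$\varepsilon$ for all but a fraction $\delta$ of the circuits. This is the
average-case notion of sampling used in \cite{AGLLV}.

\subsection{Comparison with unital noise and the role of conditioning}

Let $\pi$ be the output law averaged over the gates. The algorithm of
\cite{AGLLV} expands $p/\pi$ in Pauli paths and bounds the discarded terms in
$L^2(\pi)$. Under unital noise, a nontrivial path must cross every layer, and is
damped at each of them. Under non-unital noise, a path can end at any channel.
Short paths then occur with positive density near the output, and a typical
term of the expansion contains a number of them proportional to $n$.

A local truncation does approximate each small marginal. A sampler, however,
conditions on a record whose probability is exponentially small, and dividing
by this probability destroys an additive error bound. We therefore keep the
whole exterior likelihood as an unexpanded nonnegative factor. It is removed
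only at the last step, by integrating over the record.

\section{Local filters from a linear comparison}\label{sec:filter}

Throughout this section, all channels satisfy $|\tau|\le1/2$. The $2$-design
property is not used.

\subsection{Reference circuits on a common record space}

Fix an integer $\ell\ge2$, and put
\[
 \kappa:=3^D,\qquad q:=(\ell+1)^D.
\]
A \emph{block} is a cube $\ell z+\{0,\ldots,\ell-1\}^D$, $z\in\mathbb Z^D$, that
meets $V$. The set of blocks is $\cB$. Two blocks are adjacent when
$\|z-z'\|_\infty=1$. For $\Gamma\subset\cB$, let $\overline\Gamma$ consist of
$\Gamma$ and all its neighbors, so that $|\overline\Gamma|\le\kappa|\Gamma|$. We
call $\Gamma$ and $\Gamma'$ \emph{separated} if
$\overline\Gamma\cap\Gamma'=\varnothing$.

Assign each gate, in every layer, to the block containing its lexicographically
first qubit. Let $Q(\Gamma)$ be the set of qubits on which the gates assigned to
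$\Gamma$ act. The gates of block $z$ act inside $\ell z+\{0,\ldots,\ell\}^D$.
Hence $|Q(\Gamma)|\le q|\Gamma|$, and separated sets of blocks have disjoint
sets of qubits.

For $\Omega\subset\cB$, the \emph{reference circuit} keeps the gates assigned to
$\Omega$. Every other gate is replaced by the channel that resets its qubits to
the maximally mixed state. Denote the output law by $p^\Omega$. Then
$p^{\cB}=p$, while $\pi:=p^\varnothing$ is a product law with
\[
 \pi_j(x_j)=\langle x_j|\cN_{j,d}(I/2)|x_j\rangle\ge1/4.
\]
Define the likelihoods and their centered components by
\begin{equation}\label{eq:Zf}
 Z_\Lambda(\Omega):=\frac{p^\Omega(x_\Lambda)}{\pi(x_\Lambda)},\qquad
 f_\Lambda(\Gamma):=\sum_{\Omega\subset\Gamma}(-1)^{|\Gamma\setminus\Omega|}
 Z_\Lambda(\Omega).
\end{equation}
Both are functions of the gates and of $x_\Lambda$. Finally, set
\begin{equation}\label{eq:eta}
 \eta:=\bigl(36\,(2\kappa^2)^{8(\kappa+1)}\bigr)^{-2\kappa}.
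\end{equation}
This number does not depend on $\ell$, and $\kappa^2\eta\le1/2$.

\begin{proposition}\label{prop:filter}
Assume that
\begin{equation}\label{eq:small}
 \E\bigl[\|f_V(\Gamma)\|_{L^1(\pi)}\bigr]\le\eta^{|\Gamma|}
 \qquad\text{for every }\Gamma\subset\cB.
\end{equation}
Then Theorem~\ref{thm:filter}\textup{(i)} holds with $K$ depending only on $D$
and $\ell$.
\end{proposition}

We assume \eqref{eq:small} for the rest of this section. Since
$f_\Lambda(\Gamma)$ is the conditional expectation of $f_V(\Gamma)$ given
$x_\Lambda$ under $\pi$, the same bound holds for every $\Lambda$.

\begin{lemma}\label{lem:basic}
The likelihood $Z_\Lambda(\Omega)$ is nonnegative and has mean one under $\pi$.
It depends only on the circuit and the record on $Q(\Omega)$, and
$|f_\Lambda(\Gamma)|\le2^{(2q+1)|\Gamma|}$. If $\Gamma$ and $\Gamma'$ are
separated, then
$f_\Lambda(\Gamma\cup\Gamma')=f_\Lambda(\Gamma)f_\Lambda(\Gamma')$. For
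$u\in\Omega$,
\begin{equation}\label{eq:recursion}
 Z_\Lambda(\Omega)=Z_\Lambda(\Omega\setminus\{u\})
 +\sum_{\substack{C\subset\Omega\text{ connected}\\ u\in C}}
 f_\Lambda(C)\,Z_\Lambda(\Omega\setminus\overline C).
\end{equation}
\end{lemma}

\begin{proof}
The first assertion holds because $p^\Omega$ is a probability law. Each replaced
gate is a product of single-qubit resets. The reference circuit therefore
factorizes between $Q(\Omega)$ and the remaining qubits, whose outcomes are
independent with laws $\pi_j$. This gives the locality statement and the bound
$Z_\Lambda(\Omega)\le4^{q|\Omega|}$, from which the bound on $f_\Lambda$ follows.
The same factorization shows that $Z_\Lambda$ is multiplicative over separated
sets. By \eqref{eq:Zf}, so is $f_\Lambda$. M\"obius inversion gives
$Z_\Lambda(\Omega)=\sum_{\Gamma\subset\Omega}f_\Lambda(\Gamma)$. Sorting the sets
$\Gamma$ that contain $u$ by the connected component of $u$ proves
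\eqref{eq:recursion}.
\end{proof}

Now fix $i$ and $\Lambda\subset V\setminus\{i\}$, and write $f:=f_\Lambda$. For
records with $p(x_\Lambda)>0$, define
\[
 R(A):=\frac{Z_\Lambda(\cB\setminus A)}{Z_\Lambda(\cB)},\qquad A\subset\cB.
\]
The next lemma is our counterpart of the linear stability estimate in
\cite{Guo}. It is the only place where the true law of the record enters the
comparison.

\begin{lemma}\label{lem:change}
Let $\overline\Gamma\subset A$, and let $G$ depend only on the gates and on
$x_{\Lambda\cap Q(\Gamma)}$. Then
\[
 \bE\bigl[|G|\,R(A)\bigr]\le\E\bigl[\|G\|_{L^1(\pi)}\bigr].
\]
In particular, $\bE[|f(\Gamma)|R(A)]\le\eta^{|\Gamma|}$.
\end{lemma}

\begin{proof}
Fix the gates. Since $p(x_\Lambda)=\pi(x_\Lambda)Z_\Lambda(\cB)$, the denominator
of $R(A)$ cancels:
\[
 \sum_{x_\Lambda:\,p(x_\Lambda)>0}p(x_\Lambda)\,|G|\,R(A)
 \le\sum_{x_\Lambda}\pi(x_\Lambda)\,|G|\,Z_\Lambda(\cB\setminus A).
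\]
The sets $\Gamma$ and $\cB\setminus A$ are separated. Thus $G$ and
$Z_\Lambda(\cB\setminus A)$ depend on disjoint sets of outcomes and are
independent under $\pi$. The second factor has mean one.
\end{proof}

Let $v$ be the block of the gate that acts on $i$ in layer $d$, and put
$\Lambda':=\Lambda\cup\{i\}$. If $v\notin\Omega$, then under $p^\Omega$ the
outcome $x_i$ has law $\pi_i$ and is independent of the others. Hence
$Z_{\Lambda'}(\Omega)=Z_\Lambda(\Omega)$. Applying \eqref{eq:recursion} to
$Z_{\Lambda'}(\cB)$ with $u=v$ gives
\begin{equation}\label{eq:filter}
 p(x_i=0\mid x_\Lambda)=\pi_i(0)R(\{v\})
 +\sum_{C\ni v\text{ connected}}g(C)\,R(\overline C),
 \qquad g(C):=\pi_i(0)\,f_{\Lambda'}(C)\big|_{x_i=0}.
\end{equation}
Here $\|g(C)\|_{L^1(\pi)}\le\|f_{\Lambda'}(C)\|_{L^1(\pi)}$. It remains to
approximate the ratios $R(A)$ for small connected sets $A$.

\subsection{A linear program for the likelihood ratios}

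Let $\cA_j$ consist of the empty set and the connected sets of at most $j$ blocks
that contain $v$. Lemma~\ref{lem:count} gives $|\cA_j|\le\kappa^{2j}$. Fix an even
integer $m\ge2$, and put
\[
 m':=(\kappa+1)m,\qquad J:=(2\kappa^2)^{m'},\qquad
 \cP:=\{(A,\Gamma):A\in\cA_{m'},\ \overline\Gamma\subset A\}.
\]
Then $|\cP|\le J$. Write $\partial A:=\overline A\setminus A$ when $A$ is
nonempty, and $\partial\varnothing:=\{v\}$. For $A\in\cA_m$ and $u\in\partial A$,
let $\cC(A,u)$ be the family of connected sets that contain $u$ and are disjoint
from $A$. The \emph{residual} of a function $r:\cA_{m'}\to\mathbb R$ is
\[
 e_r(A,u):=r(A)-r(A\cup\{u\})
 -\sum_{C\in\cC(A,u),\ |C|\le m}f(C)\,r(A\cup\overline C).
\]
All the arguments of $r$ in this formula belong to $\cA_{m'}$.

For $\theta\ge1$, we call $r$ \emph{$\theta$-feasible} if $r\ge0$,
$r(\varnothing)=1$, and
\begin{align}
 |f(\Gamma)|\,r(A)&\le\theta J^2\eta^{|\Gamma|},
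 &&(A,\Gamma)\in\cP,\label{eq:L1}\\
 |f(\Gamma)|\,|e_r(A,u)|&\le\theta J^4\eta^m,
 &&(A,\Gamma)\in\cP,\ |A|\le m,\ u\in\partial A.\label{eq:L2}
\end{align}
For given gates and record, these are linear constraints on $r$.

\begin{lemma}\label{lem:feasible}
With probability at least $1-2/J$ over the gates and the record, $R$ is
$1$-feasible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:change} and Markov's inequality, each constraint in
\eqref{eq:L1} fails with probability at most $J^{-2}$. There are at most $J$ of
them.

Equation~\eqref{eq:recursion}, with $\Omega=\cB\setminus A$, gives
\[
 e_R(A,u)=\sum_{C\in\cC(A,u),\ |C|>m}f(C)\,R(A\cup\overline C).
\]
If $\overline\Gamma\subset A$, then $\Gamma$ is separated from every such $C$, so
$f(\Gamma)f(C)=f(\Gamma\cup C)$. Lemmas~\ref{lem:change} and~\ref{lem:count} yield
\[
 \bE\bigl[|f(\Gamma)|\,|e_R(A,u)|\bigr]
 \le\sum_{j>m}(\kappa^2\eta)^j\le(\kappa^2\eta)^m\le J\eta^m.
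\]
Each constraint in \eqref{eq:L2} therefore fails with probability at most
$J^{-3}$. Their number is at most $J\kappa m\le J^2$.
\end{proof}

\subsection{Uniform stability of the feasible set}

The following estimate is deterministic.

\begin{lemma}\label{lem:stability}
If $r$ and $r'$ are $3$-feasible, then $|r(A_0)-r'(A_0)|\le2^{-m}$ for every
$A_0\in\cA_{m/2}$.
\end{lemma}

\begin{proof}
Set $\Delta(A,A'):=r(A)r'(A')-r(A')r'(A)$. Then
\[
 \Delta(A,A)=0,\qquad \Delta(A_0,\varnothing)=r(A_0)-r'(A_0).
\]
We expand the second quantity along a tree, trying at each step to make the two
arguments equal. A node has a label $(A,\Gamma;A',\Gamma')\in\cP\times\cP$ and the
value $f(\Gamma)f(\Gamma')\Delta(A,A')$. The root has the label
$(A_0,\varnothing;\varnothing,\varnothing)$. A node is a leaf if $A=A'$ or
$\max\{|A|,|A'|\}>m$.

Consider any other node, and suppose first that $A'\not\subset A$. There is a
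block $u\in A'\cap\partial A$. Indeed, we can take $u=v$ when $A$ is empty, and
otherwise we use that $A'$ is connected and meets $A$ at $v$. Choose one such
$u$. The children of the node are
\[
 (A\cup\{u\},\Gamma;A',\Gamma')\qquad\text{and}\qquad
 (A\cup\overline C,\Gamma\cup C;A',\Gamma'),\quad C\in\cC(A,u),\ |C|\le m.
\]
Since $f(\Gamma)f(C)=f(\Gamma\cup C)$, the value of the node is the sum of the
values of its children plus the error
\begin{equation}\label{eq:node}
 f(\Gamma)f(\Gamma')\bigl(e_r(A,u)\,r'(A')-r(A')\,e_{r'}(A,u)\bigr).
\end{equation}
If $A'\subsetneq A$, we perform the same step with the roles of the two pairs
exchanged. In either case $|A|+|A'|$ increases, so the tree is finite. By
induction, every node satisfies
\begin{equation}\label{eq:invariant}
 A\cup A'\subset A_0\cup\overline\Gamma\cup\overline{\Gamma'}.
\end{equation}

Distinct nodes have distinct labels. If one node is an ancestor of the other,
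their values of $|A|+|A'|$ differ. Otherwise their branches separate at some
step, say at a block $u$ for the first pair. The choice made there can be read
from the set $\Gamma$ of any descendant. The block $u$ belongs to $\Gamma$ exactly
when a set $C$ was chosen, and $C$ is then the component of $u$ in $\Gamma$. This
holds because every set added to $\Gamma$ is disjoint from the current set $A$,
which contains the current $\overline\Gamma$ and all blocks already treated for
that pair. Consequently, the tree has at most $J^2$ nodes.

By \eqref{eq:L1} and \eqref{eq:L2}, each error \eqref{eq:node} has absolute value
at most $18J^6\eta^m$. A leaf with $A=A'$ has value zero. At any other leaf,
\eqref{eq:invariant} gives $m<m/2+\kappa(|\Gamma|+|\Gamma'|)$. Its value is thus
bounded, using \eqref{eq:L1}, by
\[
 18J^4\eta^{|\Gamma|+|\Gamma'|}\le18J^4\eta^{m/(2\kappa)}.
\]
Summing over the nodes and using \eqref{eq:eta}, we obtain
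\[
 |\Delta(A_0,\varnothing)|\le18J^8\eta^{m/(2\kappa)}=18\cdot36^{-m}\le2^{-m}.
 \qedhere
\]
\end{proof}

\subsection{Construction of the estimator and conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:filter}]
Put $m:=(2q+2\kappa+2)k$. Implicit constants in this proof depend on $D$ and
$\ell$.

The family $\cP$ can be listed in time $2^{O(k)}$ by the walks of
Lemma~\ref{lem:count}. Each coefficient of the linear program, and each $g(C)$
with $|C|\le k$, is obtained from $2^{O(k)}$ reference circuits on at most $qm'$
qubits. Direct evolution of their density matrices gives $O(k)$ correct bits in
time $(2^kd)^{O(1)}$. All these qubits lie within distance $O(k)$ of $i$.

The constraints \eqref{eq:L1} with $\Gamma=\varnothing$ have exact coefficients
and read $r(A)\le\theta J^2$. We round the other coefficients so that, for
$0\le r\le2J^2$, each left-hand side in \eqref{eq:L1} and \eqref{eq:L2} changes by
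at most $\eta^{m'}$. This requires $O(k)$ bits. We then solve the rounded program
with $\theta=2$, which takes time $2^{O(k)}$ \cite{Kh}. Every $1$-feasible function
solves this program, and every solution is $3$-feasible.

If there is no solution, set $\widehat p_k:=1/2$. Otherwise let $r$ be the solution
found, and compute
\[
 \pi_i(0)\,r(\{v\})+\sum_{\substack{C\ni v\text{ connected}\\|C|\le k}}
 g(C)\,r(\overline C)
\]
to within $2^{-k}$ by a dyadic number. Let $\widehat p_k$ be the nearest point of
$[0,1]$.

We compare this with \eqref{eq:filter}. By Lemma~\ref{lem:change}, the terms with
$|C|>k$ have total expected absolute value at most
$\sum_{j>k}(\kappa^2\eta)^j\le2^{-k}$. Suppose that $R$ is $1$-feasible. Since
$|\overline C|\le\kappa k\le m/2$, Lemma~\ref{lem:stability} applies to each
remaining term. Replacing $R$ by $r$ in these terms costs at most
\[
 \kappa^{2k}\,2^{(2q+1)k}\,2^{-m}\le2^{-k}.
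\]
The event that $R$ is not $1$-feasible contributes at most $2/J\le2\cdot2^{-k}$.
Including the rounding, the expected error is at most $5\cdot2^{-k}$. Running the
construction with $k+3$ in place of $k$ proves \eqref{eq:target}.
\end{proof}

\section{Centered gate fluctuations}\label{sec:fluct}

This section verifies the assumption of Proposition~\ref{prop:filter}.

\begin{proposition}\label{prop:fluct}
There are $\ell\ge2$, $\tau_*\in(0,1/2]$ and $\beta_*$, depending only on $D$, such
that Hypothesis~\ref{hyp} implies
\[
 \E\bigl[\|f_V(\Gamma)\|_{L^2(\pi)}^2\bigr]\le\eta^{2|\Gamma|}
 \qquad\text{for every }\Gamma\subset\cB.
\]
\end{proposition}

We first bound the left-hand side by a sum of positive weights. We then prove
the two exponential moments and combine them at the scale of the blocks.
Throughout, Hypothesis~\ref{hyp} holds with some $\tau_*\le1/2$.

\subsection{Pauli paths and their supports}

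A \emph{history} is a family $\xi=(\xi_t^-,\xi_t^+)_{1\le t\le d}$ of subsets of
$V$, placed just before and just after each layer of gates. Its weight $w(\xi)$ is
the product of the following factors.
\begin{itemize}[leftmargin=*,itemsep=.2em]
\item A gate $g$ of layer $t$ contributes $1$ if both $\xi_t^-\cap g$ and
$\xi_t^+\cap g$ are empty, and $0$ if exactly one of them is empty. If neither is
empty, the gate is \emph{used} and contributes
$3^{|\xi_t^-\cap g|}/(4^{|g|}-1)$.
\item A channel $\cN_{j,t}$ with $t<d$ contributes $1$ if $j$ lies in neither of
$\xi_t^+$ and $\xi_{t+1}^-$. It contributes $s$ if $j$ lies in both, $a$ if $j$ lies
only in $\xi_{t+1}^-$, and $0$ if $j$ lies only in $\xi_t^+$. Here $a$ and $s$ are the
parameters \eqref{eq:abs} of that channel.
\item The input contributes $3^{-|\xi_1^-|}$.
\end{itemize}
We consider only histories of positive weight, and read them from the output,
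the \emph{top}, down to the input. In this direction, a two-qubit gate sends any
nonempty subset of its qubits to each singleton with weight $1/5$, and to the pair
with weight $3/5$. A single-qubit gate changes nothing. A channel keeps an
occupied site with weight $s$ and empties it with weight $a$.

Write $\tp(\xi):=\xi_d^+$. Let the \emph{range} $\rg(\xi)$ be the union of all the
sets $\xi_t^\pm$, and let $\bl(\xi)$ be the set of blocks of the used gates. The
empty history has weight one.

\begin{lemma}\label{lem:paths}
For every $\Gamma\subset\cB$,
\[
 \E\bigl[\|f_V(\Gamma)\|_{L^2(\pi)}^2\bigr]\le\sum_{\xi:\,\bl(\xi)=\Gamma}w(\xi).
\]
\end{lemma}

\begin{proof}
The two positive operators $\cN_{j,d}^*(|x\rangle\langle x|)$, $x\in\{0,1\}$, sum
to $I$. They can therefore be written as $\pi_j(x)(I+\chi_j(x)\,e_j\cdot\sigma)$,
where $e_j$ is a unit vector, $|\chi_j|\le1$, and $\chi_j$ is centered under $\pi_j$.
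Absorbing a fixed rotation into the last gate preserves the $2$-design property
and the reset channel. We may thus assume that $e_j\cdot\sigma=\sigma^3$.

Let $\varrho^\Omega$ be the state of the reference circuit just after the last layer
of gates. Put
$X:=\sum_{\Omega\subset\Gamma}(-1)^{|\Gamma\setminus\Omega|}\varrho^\Omega$ and
$\sigma^3_S:=\prod_{j\in S}\sigma^3_j$. Then
\[
 f_V(\Gamma)=\sum_{S\subset V}\Tr(\sigma_S^3X)\prod_{j\in S}\chi_j(x_j),
 \qquad\text{so}\qquad
 \|f_V(\Gamma)\|_{L^2(\pi)}^2\le\sum_{S\subset V}\Tr(\sigma_S^3X)^2.
\]

Expand $\Tr(\sigma_S^3\varrho^\Omega)$ by inserting the Pauli basis before and after
every layer. A gate $U$ on $g$ has the matrix elements
$c_U(P,P'):=2^{-|g|}\Tr(PUP'U^*)$. We have $c_U(I,I)=1$, and $c_U(P,P')=0$ when
exactly one argument is $I$. The only nonzero element of the reset channel is the
one at $(I,I)$, which equals $1$. Replacing a gate therefore deletes exactly the
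Pauli paths that are nontrivial on it. By inclusion--exclusion,
$\Tr(\sigma_S^3X)$ is the sum over the paths that end in $\sigma_S^3$ and whose
nontrivial gates have exactly $\Gamma$ as their set of blocks.

For non-identity Pauli strings, the $2$-design property gives \cite{HL,AGLLV}
\[
 \E[c_U(P_1,P_1')]=0,\qquad
 \E[c_U(P_1,P_1')\,c_U(P_2,P_2')]
 =\frac{\mathbf 1\{P_1=P_2,\ P_1'=P_2'\}}{4^{|g|}-1}.
\]
Since the gates are independent, distinct paths are orthogonal. Now fix the
supports of a path and sum the expected squares over its labels
$\sigma^1,\sigma^2,\sigma^3$. A channel occupied on both sides gives
$\Tr(M^{\mathsf T}M)=3s$. A channel occupied only on its output side gives
$|\tau|^2=3a$. An occupied input gives the squared length of its Bloch vector,
which is at most $3\cdot\frac13$. Assigning each factor $3$ to the following gate
yields $w(\xi)$.
\end{proof}

In the next two proofs, gates and channels are processed one at a time. A
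\emph{cut} is a position in this sequence. A \emph{continuation} from $S$ is the part
of a history below the cut, given that the occupied set at the cut is $S$.

\subsection{An exponential moment for the density}

Put
\[
 \rho:=4\bigl(\tau_*+e^{-\beta_*/3}\bigr).
\]

\begin{lemma}\label{lem:density}
For every $F\subset V$,
\[
 \sum_{\xi:\,\tp(\xi)\subset F}w(\xi)\,2^{|\tp(\xi)|}\le e^{\rho|F|}.
\]
\end{lemma}

\begin{proof}
At a given cut, let $h(S)$ be the total weight of the continuations from $S$. The
function $h$ is nonincreasing for inclusion. This is true at the input, where
$h(S)=3^{-|S|}$. A gate preserves the property, because it applies the same
probability law to all nonempty subsets of its qubits. A channel preserves it
because $a+s\le1$.

For $z\in[0,2]^V$, put $\Phi(z):=\sum_Sh(S)\prod_{j\in S}z_j$ and
$\lambda_j:=\log(1+z_j)$. We must bound $\Phi$ at the top for $z=2\cdot\mathbf 1_F$.
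We move the cut downwards and change $z$ at each step.

At a gate $\{i,j\}$, put $y:=\sqrt{(1+z_i)(1+z_j)}-1\le2$. The nonempty subsets of
the gate have total weight $N:=2y+y^2$. Below the gate, the two singletons and
the pair have weights $N/5$, $N/5$ and $3N/5$. Since $y\le3$, we have
$y^2\le3N/5$. Moving weight from the pair to the singletons can only increase the
sum, so these weights may be replaced by $y$, $y$ and $y^2$. Thus $\Phi$ does not
decrease when we cross the gate and replace $\lambda_i,\lambda_j$ by their mean.

At a channel on qubit $j$, the weights $(1,z_j)$ of the empty and occupied states
become
\[
 (1+az_j,\ sz_j)\le(1+az_j)\,\bigl(1,\ (1-b)z_j\bigr).
\]
We replace $z_j$ by $(1-b)z_j$ at the cost of a factor $1+az_j$. The new value
$\lambda_j'$ satisfies
\[
 \lambda_j-\lambda_j'\ge\frac{bz_j}{1+z_j}\ge\frac{bz_j}3\ge\frac{b\lambda_j}3.
\]
By Lemma~\ref{lem:channel}, the cost satisfies
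$\log(1+az_j)\le\tau_*bz_j\le3\tau_*(\lambda_j-\lambda_j')$.

The sum $\sum_j\lambda_j$ starts at $|F|\log3$ and is conserved by the gates. The
product of all the costs is therefore at most $\exp(3\tau_*|F|\log3)$. Moreover,
$\lambda$ is averaged at each gate and multiplied by at most $e^{-b/3}$ at each
channel. Decomposing these averages into causal paths shows that
$\sum_j\lambda_j\le e^{-\beta/3}|F|\log3$ at the input. There
$\Phi(z)=\prod_j(1+z_j/3)\le\exp(\sum_j\lambda_j)$. Since $3\log3<4$, the lemma
follows.
\end{proof}

\subsection{An exponential moment for the range}

\begin{lemma}\label{lem:range}
For every $S\subset V$,
\[
 \sum_{\xi:\,\tp(\xi)=S}w(\xi)\,(3/2)^{|\rg(\xi)|}\le1.
\]
\end{lemma}

\begin{proof}
At a given cut and for $S\subset T\subset V$, let $h(S,T)$ be the sum, over the
continuations from $S$, of their weight times $(3/2)^{|T\cup\text{range}|}$. It is
nondecreasing in $T$. For $\zeta\subset T$, let $S_\zeta$ be the random subset that
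keeps each element of $\zeta$ independently with probability $3/4$. This is the
support of a uniform Pauli string on $\zeta$. Let $H(\zeta,T)$ be the mean of
$h(S_\zeta,T)$. We claim that, at every cut,
\begin{equation}\label{eq:H}
 H(\zeta,T)\le2^{-|\zeta|}(3/2)^{|T|}.
\end{equation}

At the input, equality holds because $\frac14+\frac34\cdot\frac13=\frac12$. Assume
\eqref{eq:H} below a gate or a channel, and write $H^+$ for the function above it.
If the operation does not meet $\zeta$, then $H^+(\zeta,T)=H(\zeta,T)$. The same
holds for a gate contained in $\zeta$, since it preserves the law of $S_\zeta$.

Consider a gate $\{i,j\}$ with $i\in\zeta$ and $j\notin\zeta$. Below the gate, the
support on $\{i,j\}$ is empty with probability
$\frac14=\frac15+\frac45\cdot\frac1{16}$. Otherwise it is the support of a uniform
non-identity string. The new law is therefore a mixture of those of
$S_{\zeta\setminus\{i\}}$ and $S_{\zeta\cup\{j\}}$, and
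\[
 H^+(\zeta,T)\le\tfrac15H(\zeta\setminus\{i\},T)
 +\tfrac45H(\zeta\cup\{j\},T\cup\{j\}).
\]
This gives \eqref{eq:H}, because
$\frac15\cdot2+\frac45\cdot\frac12\cdot\frac32=1$.

At a channel on $j\in\zeta$, the weights $(\frac14,\frac34)$ become
$(\frac14+\frac34a,\frac34s)$. Hence
\[
 H^+(\zeta,T)=s\,H(\zeta,T)+\tfrac14(1-s+3a)\,H(\zeta\setminus\{j\},T).
\]
The resulting factor is $s+\frac12(1-s+3a)=1+a-b/2$, which is at most one by
Lemma~\ref{lem:channel}. This proves the claim.

At the top, the event $S_S=S$ has probability $(3/4)^{|S|}$. Thus
$h(S,S)\le(4/3)^{|S|}H(S,S)\le1$.
\end{proof}

\subsection{Interpolation and passage to blocks}

\begin{proof}[Proof of Proposition~\ref{prop:fluct}]
Put
\[
 \Theta:=e\,\eta^{-2},\qquad \delta:=(2\kappa^2\Theta)^{-1},\qquad
 \alpha:=\frac{\log2}{\log(2q)}.
\]
As $\ell\to\infty$, we have $\alpha\ell\to\infty$. We first choose $\ell$, and then
$\tau_*$ and $\beta_*$, so that
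\begin{equation}\label{eq:choice}
 e\,(2/3)^{\alpha\ell/(4\kappa)}\le\delta,\qquad
 e^{2\kappa q\rho}-1\le\delta^{2\kappa}.
\end{equation}
In particular, $q\rho\le1$.

Call a nonempty history \emph{connected} if its range is connected in
$\mathbb Z^D$. By Lemma~\ref{lem:blocks}, its set of blocks is then connected. For a
connected set $C\subset\cB$, let $W(C)$ be the total weight of the connected
histories with $\bl(\xi)=C$. All of them satisfy $\tp(\xi)\subset Q(C)$. We show that
\begin{equation}\label{eq:W}
 W(C)\le\delta^{|C|}.
\end{equation}

Suppose that $|C|<2\kappa$. Apply Lemma~\ref{lem:density} with $F=Q(C)$ and subtract
the empty history. By \eqref{eq:choice},
$W(C)\le e^{\rho q|C|}-1\le\delta^{2\kappa}\le\delta^{|C|}$.

Suppose that $|C|\ge2\kappa$. Lemma~\ref{lem:blocks} gives
$|\rg(\xi)|\ge\ell|C|/(4\kappa)$ for the histories counted in $W(C)$. The choice of
$\alpha$ ensures that
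\[
 (3/2)^{\alpha|\rg(\xi)|}
 =\Bigl((3/2)^{|\rg(\xi)|}q^{-|\tp(\xi)|}\Bigr)^{\alpha}
  \Bigl(2^{|\tp(\xi)|}\Bigr)^{1-\alpha}.
\]
H\"older's inequality and Lemmas~\ref{lem:range} and~\ref{lem:density} therefore give
\[
 \sum_{\xi:\,\tp(\xi)\subset Q(C)}w(\xi)\,(3/2)^{\alpha|\rg(\xi)|}
 \le(1+1/q)^{\alpha q|C|}\,e^{(1-\alpha)\rho q|C|}\le e^{|C|}.
\]
Together with the first condition in \eqref{eq:choice}, this proves \eqref{eq:W}.

Finally, restrict an arbitrary history to each connected component of its range.
No gate meets two components. The restrictions are thus distinct connected
histories. They determine the original one, their weights multiply to its weight,
and their sets of blocks have union $\bl(\xi)$. Consequently,
\[
 \Theta^{|\Gamma|}\sum_{\xi:\,\bl(\xi)=\Gamma}w(\xi)
 \le\prod_{\substack{\xi\text{ connected}\\ \bl(\xi)\subset\Gamma}}
 \bigl(1+w(\xi)\Theta^{|\bl(\xi)|}\bigr)
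 \le\exp\Bigl(|\Gamma|\sum_{j\ge1}(\kappa^2\Theta\delta)^j\Bigr)=e^{|\Gamma|},
\]
where we used \eqref{eq:W} and Lemma~\ref{lem:count}. Since $e/\Theta=\eta^2$,
Lemma~\ref{lem:paths} concludes the proof.
\end{proof}

\begin{remark}
Lemma~\ref{lem:density} involves the ratio $a/b$, rather than the sum of $a$ over all
layers. This ratio is small for weak noise because $a$ is quadratic in $\tau$, while
$b$ is at least linear in $|\tau|$. This is why no upper bound on the depth is needed.
\end{remark}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:filter}]
Choose $\ell$, $\tau_*$ and $\beta_*$ as in Proposition~\ref{prop:fluct}. The
Cauchy--Schwarz inequality gives \eqref{eq:small}, and
Proposition~\ref{prop:filter} proves (i).

For (ii), put $k:=\lceil\dist(F_1,F_3)/K\rceil-1$. If $k=0$, the bound follows from
$I(x_{F_1}:x_{F_3}\mid x_{F_2})\le|F_1|$. Assume that $k\ge1$. By the chain rule, the
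conditional mutual information is a sum of $|F_1|$ terms
$I(x_i:x_{F_3}\mid x_F)$, where $i\in F_1$ and $F\subset(F_1\cup F_2)\setminus\{i\}$.
Apply (i) with $\Lambda=F\cup F_3$. Since $Kk<\dist(F_1,F_3)$, the estimator does not
depend on $x_{F_3}$. Conditional Jensen's inequality gives
$\bE|p(x_i=0\mid x_F)-\widehat p_k|\le2^{-k}$, and hence
\[
 \bE\bigl|p(x_i=0\mid x_F)-p(x_i=0\mid x_\Lambda)\bigr|\le2^{1-k}.
\]
The binary entropy satisfies $|h_2(y)-h_2(y')|\le h_2(|y-y'|)\le2|y-y'|^{1/2}$. Each
term therefore has expectation at most
$2\cdot2^{(1-k)/2}\le4\cdot2^{-\dist(F_1,F_3)/(2K)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Number the qubits from $1$ to $n$, and put $k:=\lceil\log_2(n/\varepsilon)\rceil$.
Given $x_1,\ldots,x_{i-1}$, compute $\widehat p_k$ with $\Lambda=\{1,\ldots,i-1\}$, and
set $x_i=0$ with this probability. The total time is $(nd/\varepsilon)^{K'}$.

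Couple this procedure with exact sequential sampling from $p$, using the same
uniform variable at each step. The probability that both procedures produce a
given prefix is at most its probability under $p$. Summing over the position of
the first disagreement, we obtain
\[
 \E\bigl[d_{\mathrm{TV}}(p,\widetilde p)\bigr]
 \le\sum_{i=1}^n\bE\bigl|p(x_i=0\mid x_1,\ldots,x_{i-1})-\widehat p_k\bigr|
 \le n2^{-k}\le\varepsilon.
\]
This proves (i).

For a fixed non-unitary channel, Lemma~\ref{lem:channel} gives $b>0$, and
$\beta=(d-1)b$. Thus Hypothesis~\ref{hyp} holds when $d\ge1+\beta_*/b$. If $D=1$ and
$d<1+\beta_*/b$, the output state is a matrix product operator with bond dimension
at most $16^d$, a constant depending only on $b$. All marginals
$p(x_1,\ldots,x_i)$ can then be computed to $O(n+\log(1/\varepsilon))$ bits in
polynomial time, and sequential sampling gives \eqref{eq:TV}.
\end{proof}

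\appendix

\section{Counting estimates}

\begin{lemma}\label{lem:count}
For $j\ge1$, fewer than $\kappa^{2j}$ connected sets of at most $j$ blocks contain a
given block.
\end{lemma}

\begin{proof}
By traversing a spanning tree, we obtain such a set as the range of a walk with
$2j-2$ steps that starts at the given block and may stay in place. Each step has
at most $\kappa$ choices.
\end{proof}

\begin{lemma}\label{lem:blocks}
If $\xi$ is a connected history, then $\bl(\xi)$ is connected and
\[
 |\bl(\xi)|\le\kappa\bigl(1+2|\rg(\xi)|/\ell\bigr).
\]
\end{lemma}

\begin{proof}
Every used gate meets the range, and every site of the range belongs to a used
gate. If two gates contain equal or neighboring sites, their first qubits are at
distance at most $2\le\ell$. Their blocks are then equal or adjacent, which proves
connectedness.

The range is visited by a nearest-neighbor walk with fewer than $2|\rg(\xi)|$
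vertices. Cut this walk into at most $1+2|\rg(\xi)|/\ell$ pieces, each with at most
$\ell$ vertices. A gate meeting a piece lies within distance $\ell$ of the first
vertex of that piece. It is therefore assigned to one of at most $\kappa$ blocks.
\end{proof}

\end{document}
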